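\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}

\begin{document}

\title{On two-ended coverings of normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a subgroup of the fundamental group of a normal complex algebraic variety, whose Schreier graph is non-amenable and has at least two ends. We show that $H$ comes from a fibration of a finite cover over a hyperbolic orbifold curve, except possibly when $H$ is finitely generated and has finitely many double cosets. This applies to actions on CAT(0) cube complexes of arbitrary dimension, and determines which Coxeter groups are fundamental groups of normal varieties.
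\end{abstract}

\maketitle

\section{Introduction}

Since the work of M. Gromov and R. Schoen \cite{GS} on actions on trees, a recurring theme has been that a cut in a K\"ahler group comes from a map to a curve. Say that a subgroup $H$ of a finitely generated group $G$ has $k$ ends if its Schreier graph does. Call $H$ {\it stable} if this graph is non-amenable, that is, if there is no $G$-invariant mean on $G/H$. For compact K\"ahler manifolds, T. Delzant and M. Gromov \cite{DG} proved that a stable subgroup with at least three ends gives a fibration of a finite cover over a hyperbolic curve. T. Napier and M. Ramachandran \cite{NR} removed the stability assumption.

Three ends provide two independent pluriharmonic functions, to which a Castelnuovo--de Franchis argument applies. Two ends provide only one. Yet by M. Sageev's work \cite{Sa}, two ends is what an action on a CAT(0) cube complex supplies. T. Delzant and P. Py \cite{DP} obtained a fibration of a finite cover of a compact K\"ahler manifold from such an action, assuming that the complex is finite dimensional, locally finite and irreducible, and that the action is essential, with no invariant flat and no fixed point at infinity. For smooth quasi-projective varieties, actions on trees with separable edge stabilizers were treated by X. Wu and S. Ye \cite[Proposition 7.2]{WY}.

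The point of this note is that {\it a third end can be replaced by infinitely many double cosets}, on varieties which may be both open and singular.

\medskip

We now state the results. Throughout, $X$ is an irreducible normal complex algebraic variety, $\tX$ is its universal cover and $G=\pi_1(X)$. We call a subgroup $H\subset G$ {\it fibred} if there are a connected finite \'etale cover $Y\to X$ and a surjective morphism $f:Y\to S$ to a smooth curve, with connected general fibre, having the following properties.
\begin{itemize}
\item The image $K\subset\pi_1(Y)$ of the fundamental group of a general fibre is normal, and $K\cap H$ has finite index in $K$.
\item The group $\Lambda=\pi_1(Y)/K$ acts on the unit disc $\D$ as a lattice in $PSL_2(\R)$, with quotient $S$, and $f$ lifts to an equivariant holomorphic map $\tX\to\D$.
\end{itemize}
If there is such a subgroup, then a subgroup of finite index in $G$ maps onto a non-abelian free group.

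\begin{thm}\label{main}
Let $H\subset G$ be a stable subgroup with at least two ends. If $H\backslash G/H$ is infinite, or if $H$ is not finitely generated, then $H$ is fibred.
\end{thm}

Stability cannot be omitted, as is shown by a simple abelian surface and the subgroup $\Z^3\subset\Z^4$. In the first application, no assumption is made on the dimension, local finiteness or irreducibility of the complex.

\begin{cor}\label{cube}
Let $G$ act on a CAT(0) cube complex, and let $\mathfrak h$ be a halfspace such that $g\mathfrak h\subsetneq\mathfrak h$ for some $g\in G$. If the stabilizer of $\mathfrak h$ is stable, then it is fibred.
\end{cor}

The second application concerns Serre's problem of deciding which groups are fundamental groups of varieties. For right-angled Artin groups it was solved in \cite{DPS} in the smooth case and in \cite{ADH} in the normal case. Homomorphisms from K\"ahler groups to Coxeter groups were described by P. Py \cite{Py}.

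\begin{cor}\label{cox}
For a finitely generated Coxeter group $W$, the following conditions are equivalent.
\begin{enumerate}
\item $W$ is the fundamental group of a smooth quasi-projective variety.
\item $W$ is the fundamental group of a normal variety.
\item Each irreducible factor of $W$ is finite, affine, or a free product of groups of order two.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{main} has three steps. First we attach a bounded pluriharmonic function on $\tX$ to each translate of a wall separating the ends. These functions may have infinite energy, and we construct them one curve at a time. Next we show that disjoint walls define the same foliation. Here we use the idea of Delzant and Py that a second {\it plurisubharmonic} function is enough. Finally, with infinitely many double cosets there are many disjoint walls, and this allows us to prove that the leaves are algebraic.

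Theorem \ref{main} does not settle the case of a finitely generated $H$ with finitely many double cosets, where any two walls may cross. We do not know whether such a subgroup must also be fibred.

\section{Basic facts on normal varieties, walls and growth}

We use normality in the form of Riemann's extension theorem, of Zariski's main theorem, and of the following fact \cite[(0.7)]{FL}: the fundamental group of a non-empty Zariski open subset of $X$ maps onto $G$. In particular, the preimage of such a subset in $\tX$ is connected.

The first lemma is a version of M. Dunwoody's construction of tracks \cite{Du}. Given a $G$-set $\Om$ and a subset $A\subset\Om$, call a pair $(h,k)\in\Om^2$ {\it nested} if the map $g\mapsto(1_{gA}(h),1_{gA}(k))$ from $G$ to $\{0,1\}^2$ is not surjective.

\begin{lem}\label{walls}
Suppose that $H\subset G$ has at least two ends. Then there are a finitely generated subgroup $H_0\subset H$ and a subset $A$ of $\Om=G/H_0$ such that
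\begin{enumerate}
\item $A$ and $\Om\setminus A$ are infinite, and $A\triangle gA$ is finite for all $g\in G$;
\item the pairs which are not nested form finitely many $G$-orbits.
\end{enumerate}
\end{lem}

\begin{proof}
As $G$ is finitely presented, it acts freely, properly and cocompactly on a simply connected smooth manifold $N$. Choose a compact cooriented hypersurface in $N/H$ separating two ends. It has non-zero intersection number with a proper line. Hence some component $P$ has a non-zero class in $H^1_c(N/H,\Z)$.

Let $\widetilde P\subset N$ be a component of the preimage of $P$, and let $H_0$ be its stabilizer in $H$. This group is a quotient of $\pi_1(P)$, so it is finitely generated. The complement of $\widetilde P$ has two components, both preserved by $H_0$. Let $D$ be one of them.

To $h=gH_0$ attach the wall $g\widetilde P$ and its side $D_h=gD$. The walls form a locally finite family, since $P$ is compact. Take a point $o$ lying on no wall and put $A=\{h: o\in D_h\}$. Then $gA=\{h:go\in D_h\}$, so $A\triangle gA$ is finite.

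If $A$ or its complement were finite, then $\widetilde P/H_0=P$ would bound a compact region in $N/H_0$. Its class in $H^1_c(N/H_0,\Z)$ would vanish, and so would the direct image of this class in $H^1_c(N/H,\Z)$. This proves (1).

Two disjoint connected walls give a nested pair. By local finiteness and cocompactness, there are only finitely many orbits of pairs of walls which meet. This proves (2).
\end{proof}

We normalize $d^c$ so that $dd^c=i\partial\bar\partial$. Let $V$ be plurisubharmonic on $\C^n$, with $V(0)>-\infty$, and put
$$\nu(r)=e^{-(2n-2)r}\int_{|z|<e^r}dd^cV\wedge(dd^c|z|^2)^{n-1}.$$
For a line $\ell$ through $0$, let $\nu_\ell(r)$ be the mass of $dd^c(V|_\ell)$ in the disc of radius $e^r$. These are non-decreasing functions of $r$.

\begin{lem}\label{growth}
If $\nu_\ell(r)=o(r)$ for all $\ell$ in a set of positive measure, then $\nu(r)=o(r)$. The same holds with $O(1)$ in place of $o(r)$.
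\end{lem}

\begin{proof}
We use the inequality of N. Sibony and P.-M. Wong \cite{SW}. If $Q$ is a compact subset of the unit sphere, of positive measure and invariant under multiplication by unit scalars, then there is $\sigma>0$ such that
$$\sup_{|z|\leq\sigma R}V'\leq\sup_{RQ}V'$$
for every $R>0$ and every plurisubharmonic function $V'$ on $\C^n$.

By Egorov's theorem and monotonicity, we can choose $Q$ so that the hypothesis holds uniformly for the lines meeting it. Let $V'(z)$ be the mean of $V$ on the circle $\{e^{i\theta}z\}$. Jensen's formula bounds $V'$ from above on $e^rQ$ by $o(r^2)$, respectively $O(r)$. The same bound follows for the mean of $V$ on the sphere of radius $e^r$. This mean is a non-decreasing convex function of $r$ whose derivative is a constant multiple of $\nu(r)$, and the lemma follows.
\end{proof}

\section{Pluriharmonic maps to Hilbert spaces}\label{sph}

Assume that $n=\dim X\geq2$. Choose a smooth affine open subset $X_1\subset X$ and a finite morphism $p:X_1\to\C^n$ of degree at least $2$. The preimage of a general line is a smooth connected curve whose fundamental group maps onto $\pi_1(X_1)$, see \cite[Theorem 1.1]{FL}. Move the origin to a general point. Then $p$ is \'etale over $0$, and the preceding statement applies to the lines $\ell_b$ through $0$, for $b$ in a non-empty Zariski open set $B\subset\PP^{n-1}$. Put
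$$C_b=p^{-1}(\ell_b\setminus\{0\}),\qquad X^\circ=\bigcup_{b\in B}C_b.$$
After shrinking $B$, the family $X^\circ\to B$ is the complement of a divisor \'etale over $B$ in a smooth projective family of curves. Each $C_b$ has at least three punctures, and $\pi_1(C_b)\to G$ is onto. Write $\tX_1$ and $\tX^\circ$ for the preimages of $X_1$ and $X^\circ$ in $\tX$.

Let $G$ act by isometries on a real affine Hilbert space $\A$ with a base point $o$. We make two assumptions.
\begin{itemize}
\item[(a)] The linear part of the action has no almost invariant vectors.
\item[(b)] For each $\ga\in G$, one has $\|\ga^jo-o\|=O(\sqrt{j})$ as $j\to\infty$.
\end{itemize}
We regard equivariant maps to $\A$ as sections of a flat affine bundle.

Near a puncture of $C_b$, write a local coordinate as $z=e^{2\pi i\tau}$, with $\tau=x+iy$. A section becomes a map $v$ with $v(\tau+1)=\ga v(\tau)$, where $\ga\in G$ is the local monodromy. We measure $|dv|$ in the coordinate $\tau$. A locally Lipschitz section over $C_b$ is {\it tame} if near each puncture it is harmonic and satisfies $\|v(\tau)-o\|=o(y)$, uniformly for $0\leq x\leq1$. This does not depend on the coordinate.

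\begin{thm}\label{ph}
Let $\mathcal K\subset\A$ be a non-empty closed convex invariant set. There is an equivariant pluriharmonic map $u:\tX^\circ\to\mathcal K$ which is tame over every $C_b$.
\end{thm}

For other targets, pluriharmonic maps of infinite energy were constructed by T. Mochizuki \cite{Mo} and by G. Daskalopoulos and C. Mese \cite{DM}. Our argument adapts D. Toledo's plurisubharmonicity of the energy on Teichm\"uller space \cite{To}, which goes back to an idea of Gromov; see also \cite{Ts}. We begin with a single curve $C=C_b$.

\begin{lem}\label{model}
For $\ga\in G$, let $m_\ga$ be the Poisson extension to the upper half-plane of the piecewise linear map $\R\to\A$ sending $j\in\Z$ to $\ga^jo$.
\begin{enumerate}
\item One has $m_\ga(\tau+1)=\ga m_\ga(\tau)$, and $|dm_\ga|=O(y^{-1/2})$ as $y\to\infty$.
\item Let $v$ be tame at a puncture with monodromy $\ga$. Then $w=v-m_\ga$ is bounded and has finite energy near the puncture. As $y\to\infty$, it converges uniformly to a $\ga$-invariant vector, and $|dv|\to0$.
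\end{enumerate}
\end{lem}

\begin{proof}
By (b), the boundary values at $x$ and $x+s$ differ by $O((1+|s|)^{1/2})$. So the Poisson integral converges. The gradient of the Poisson kernel has integral zero and is $O((s^2+y^2)^{-1})$, which gives (1).

The function $\|w\|$ is subharmonic on a punctured disc and is $o(\log 1/|z|)$. Hence it is bounded. Then $\|w\|^2$ extends subharmonically across the puncture, so its Laplacian $2|dw|^2$ has finite mass there. The mean value inequality gives $|dw|\to0$. Being bounded, $w$ is the Poisson integral of its values on a horizontal line. The mean ergodic theorem for $\ga$ then gives the convergence.
\end{proof}

By (1) and a partition of unity, smooth tame sections exist. Fix a representative $\ga$ of each conjugacy class of $G$, and let $e_\ga(T)$ be the energy of $m_\ga$ on $[0,1]\times[1,T]$. Let $C^T$ be obtained from $C$ by removing the regions $y>T$. The {\it renormalized energy} of a tame section is
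$$E(v)=\lim_{T\to\infty}\Big(\int_{C^T}|dv|^2-\sum_{\text{punctures}}e_\ga(T)\Big).$$
To see that the limit exists, write $v=m_\ga+w$ and integrate the mixed term by parts. The boundary term on $y=T$ tends to $0$ by Lemma \ref{model}. The limit does not depend on the local coordinates, because $|dv|\to0$. The same integration by parts shows that, if $u$ is tame and harmonic on all of $C$, then
\begin{equation}\label{min}
E(v)=E(u)+\int_C|d(v-u)|^2
\end{equation}
for every tame $v$.

\begin{lem}\label{curve}
There is a unique tame harmonic section over $C$. It takes its values in $\mathcal K$.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the space of $W^{1,2}_{loc}$ sections $w$ of the linear bundle with $\int_C|dw|^2<\infty$. Apply the Poincar\'e inequality on a relatively compact connected smooth domain in the preimage of $C$, containing a disc and its translates by a finite generating set of $G$. It shows that the generators move the mean value of $w$ by $O(\|dw\|_{L^2})$. By (a), the mean value itself is $O(\|dw\|_{L^2})$. Thus $\|dw\|_{L^2}$ controls the $L^2$ norm of $w$ on compact sets, and makes $\mathcal D$ a Hilbert space.

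Let $v$ be smooth and tame. Since $\Delta v$ has compact support, there is a unique $w\in\mathcal D$ with
\begin{equation}\label{riesz}
\int_C\langle dw,d\phi\rangle=\int_C\langle\Delta v,\phi\rangle\qquad\text{for all }\phi\in\mathcal D.
\end{equation}
Then $u=v+w$ is harmonic. Near the punctures $w$ is harmonic of finite energy, so $|dw|\to0$ and $u$ is tame. Uniqueness follows from \eqref{min} and (a).

The function $\operatorname{dist}(u,\mathcal K)$ is subharmonic on $C$ and is $o(y)$ at the punctures, so it is constant. The convex function $\Psi=\frac12\operatorname{dist}(\cdot,\mathcal K)^2$ has a $1$-Lipschitz gradient, whence
$$\Psi(a')-\Psi(a)-\langle\nabla\Psi(a),a'-a\rangle\geq\tfrac12\|\nabla\Psi(a')-\nabla\Psi(a)\|^2.$$
Let $a$ and $a'$ be the values of $u$ at the centre and at a point of a small circle, and average over the circle. The left side has mean zero, so $\nabla\Psi\circ u$ is locally constant. It vanishes by (a), which means that $u$ takes values in $\mathcal K$.
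\end{proof}

Let $u$ be the section over $X^\circ$ given on each fibre by Lemma \ref{curve}, and put $E(b)=E(u|_{C_b})$.

\begin{lem}\label{levi}
The section $u$ is smooth, and $E$ is plurisubharmonic on $B$. If $E$ is constant, then $u$ is pluriharmonic.
\end{lem}

\begin{proof}
Use local coordinates $t$ on $B$ and put $C=C_0$. Smooth compactly supported Beltrami differentials span the tangent space of the Teichm\"uller space of $C$. So the Bers fibre space \cite{Be} provides diffeomorphisms $F_t:C\to C_t$, jointly smooth and holomorphic in $t$, with $F_0=\mathrm{id}$. Their Beltrami coefficients $\mu_t$ are holomorphic in $t$ and supported in a fixed compact set.

Write $u\circ F_t=u_0+w_t$. Then $w_t\in\mathcal D$ solves \eqref{riesz} for $v=u_0$ and the conformal structure $\mu_t$. This is a coercive linear problem depending smoothly on $t$. Hence $w_t$ is smooth in $t$, and $u$ is smooth by elliptic regularity.

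In a local coordinate $z$ on $C$, the energy density of a section $v$ for the structure $\mu$ is $e_\mu(v)=4|v_{\bar z}-\mu v_z|^2/(1-|\mu|^2)$. Denoting by a dot the complex bilinear extension of the scalar product, we get
$$e_\mu(v)-e_0(v)=\frac{8|\mu|^2|v_z|^2-8\operatorname{Re}(\mu\,v_z\cdot v_z)}{1-|\mu|^2}.$$
Since $F_t$ is holomorphic near the punctures, \eqref{min} gives
$$E(t)-E(0)=\int_C(e_{\mu_t}-e_0)(u_0+w_t)+\int_Ce_0(w_t).$$
Restrict $t$ to a line, and write
$$\mu_t=t\mu+O(t^2),\qquad w_t=tw+\bar t\bar w+O(|t|^2),\qquad\eta=\partial_zu_0.$$
The coefficient of $|t|^2$ in $E(t)$ is
$$4\int_C\Big(2|\mu\eta|^2-4\operatorname{Re}(\mu\eta\cdot\overline{w_{\bar z}})+|w_z|^2+|w_{\bar z}|^2\Big).$$

Stokes' formula gives $\int|w_z|^2=\int|w_{\bar z}|^2$. Indeed, on the circle $y=T$ the $L^2$ norm of $w$ is $O(T^{1/2})$, while that of $dw$ is $o(T^{-1/2})$ along a sequence $T\to\infty$. Therefore
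$$\partial_t\partial_{\bar t}E(0)=8\int_C|w_{\bar z}-\mu\eta|^2\geq0.$$

Let $\zeta$ be a holomorphic fibre coordinate on $X^\circ$ extending $z$. At $t=0$ we have $w=u_t+u_\zeta\,\partial_tF_t$, and so $w_{\bar z}-\mu\eta=u_{t\bar\zeta}$. Suppose that $E$ is constant. Then $u_{t_i\bar\zeta}$, $u_{\zeta\bar t_j}$ and $u_{\zeta\bar\zeta}$ all vanish. The remaining coefficients $u_{t_i\bar t_j}$ of $\partial\bar\partial u$ are then flat sections of the linear bundle along each fibre, and they vanish by (a).
\end{proof}

The next lemma completes the proof of Theorem \ref{ph}.

\begin{lem}
The function $E$ is constant.
\end{lem}

\begin{proof}
Any two points of $B$ lie on an irreducible algebraic curve, so we pull $E$ back to the normalization of such a curve. Since $E$ is subharmonic, it suffices to show that $E\leq o(\log1/|s|)$ in a coordinate $s$ at each puncture.

After replacing $s$ by a root, the family of pointed curves has a stable limit at $s=0$. Each node has a neighbourhood of the form $z_1z_2=s^m$, $|z_i|\leq1$. This meets the fibre over $s$ in a neck, which is conformally a cylinder of circumference $1$ and length $O(\log1/|s|)$. Outside the necks, trivialize the family smoothly over a small closed disc. We can do so holomorphically near the marked points, and preserving the coordinates $z_i$ on the boundary circles.

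Over the slit disc $0\leq\arg s<2\pi$, the trivialization lifts to the flat bundles. Hence we can use one tame section outside the necks for all $s$. Its contribution to the renormalized energy is bounded. If $\ga$ is the monodromy around a neck, then the values of this section on the two boundary circles stay in a $C^1$-bounded set of $\ga$-equivariant maps $\R\to\A$.

Given $\epsilon>0$, the map $x\mapsto m_\ga(x+iy_0)$ has energy less than $\epsilon$ on $[0,1]$ when $y_0$ is large. Use this map on every circle of the neck, except on two collars of length $1$, where we interpolate linearly. By \eqref{min} we obtain
$$E\leq c_\epsilon+c\,\epsilon\log1/|s|,$$
with $c$ independent of $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{main}}

If $X$ is a curve, then it is hyperbolic because $G$ is non-amenable, and the identity map does the job. So assume $n\geq2$, and keep the notation of Section \ref{sph}.

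Take $H_0$, $\Om$ and $A$ as in Lemma \ref{walls}. If $H_0$ had finitely many double cosets, then so would $H$. Moreover $H$ would be generated by $H_0$ and finitely many other elements. Our hypothesis excludes this, so $G$ has infinitely many orbits on $\Om^2$.

Let $G$ act on $\A=1_A+\ell^2(\Om,\R)$, with base point $1_A$. Condition (a) holds, since $\Om$ maps onto $G/H$ and so has no invariant mean. Condition (b) holds because $|A\triangle\ga^jA|\leq j|A\triangle\ga A|$. Apply Theorem \ref{ph} to the closed convex hull $\mathcal K$ of the orbit of $1_A$. The coordinates of $u$ are pluriharmonic functions $u_h$ with values in $[0,1]$, and
$$u_{gh}(gx)=u_h(x).$$
Being bounded, they extend to $\tX_1$. As $A$ and $\Om\setminus A$ are infinite, each $u_h$ has infimum $0$ and supremum $1$. In particular it is not constant, and $0<u_h<1$. Put $\al_h=\partial u_h$, a non-zero closed holomorphic $1$-form.

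Fix $x_0\in\tX^\circ$. The numbers $\delta_h=\min(u_h(x_0),1-u_h(x_0))$ are square summable. On a compact subset of $\tX_1$, Harnack's inequality shows that $\min(u_h,1-u_h)$ and each derivative of $u_h$ are $O(\delta_h)$, uniformly in $h$. This gives the following finiteness property.

\medskip

$(F)$ For any $c>0$ and any compact subset of $\tX_1$, only finitely many $u_h$ take a value in $[c,1-c]$ on that subset.

\medskip

It also shows that
$$\Theta=\sum_{h\in\Om}i\,\al_h\wedge\bar\al_h$$
is a smooth closed semipositive form, which descends to $X_1$. Put $\psi=\log(1+|p|^2)$ and $\omega=dd^c\psi$.

\begin{lem}\label{mass}
One has $M(r):=\int_{\psi<r}\Theta\wedge\omega^{n-1}=o(r)$.
\end{lem}

\begin{proof}
Write $p_*\Theta=dd^cV$ on $\C^n$. Locally, $V$ is the trace of a smooth potential of $\Theta$ plus a pluriharmonic function. So $V$ is continuous, and $\nu_{\ell_b}(r)$ is the integral of $\Theta$ over $C_b\cap\{|p|<e^r\}$. This is $o(r)$, because $|du|\to0$ at the punctures. By Lemma \ref{growth}, $\nu(r)=o(r)$. For $r=\log(1+R^2)$, Stokes' formula gives
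$$M(r)=(1+R^2)^{1-n}\int_{|p|<R}\Theta\wedge(dd^c|p|^2)^{n-1}\leq\nu(r/2).\qedhere$$
\end{proof}

\begin{prop}\label{wedge}
If $(h_0,k_0)$ is nested, then $\al_{h_0}\wedge\al_{k_0}=0$.
\end{prop}

\begin{proof}
Let $O\subset\Om^2$ be the orbit of $(h_0,k_0)$. Since $u$ takes values in $\mathcal K$, we have $v_h+v'_k\leq1$ for all $(h,k)\in O$, where each of $v$ and $v'$ stands for either $u$ or $1-u$. Put
$$\Phi_h=\sup\{v'_k:(h,k)\in O\}.$$
As $v_h>0$ and $\Phi_h>0$, property $(F)$ shows that $\Phi_h$ is locally the maximum of finitely many $v'_k$. Thus it is locally Lipschitz and plurisubharmonic. The form
$$\Xi=\sum_h\Phi_h^2\,i\,\al_h\wedge\bar\al_h$$
descends to $X_1$ and satisfies $0\leq\Xi\leq\Theta$. On $\tX_1$ we have, in the sense of currents,
\begin{equation}\label{pos}
dd^c\Xi\geq2\,d\Phi_{h_0}\wedge d^c\Phi_{h_0}\wedge i\,\al_{h_0}\wedge\bar\al_{h_0}\geq0.
\end{equation}

Let $\chi\geq0$ be a smooth function on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\chi_r=\chi(\psi/r)$ has compact support in $X_1$, and
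\begin{align*}
\int\chi_r\,dd^c\Xi\wedge\omega^{n-2}&=\int\Xi\wedge dd^c\chi_r\wedge\omega^{n-2}\\
&\leq c\int_{r<\psi<2r}\Theta\wedge\Big(\frac{\omega}{r}+\frac{d\psi\wedge d^c\psi}{r^2}\Big)\wedge\omega^{n-2}.
\end{align*}
Since $\Theta$ is closed, the integral of $\Theta\wedge d\psi\wedge d^c\psi\wedge\omega^{n-2}$ over this region is $\int_r^{2r}M(s)\,ds$. The right side is therefore at most $2cM(2r)/r$, which tends to $0$ by Lemma \ref{mass}.

The form $\omega$ is positive on a dense open set, so \eqref{pos} gives $\partial\Phi_{h_0}\wedge\al_{h_0}=0$ almost everywhere. On some open set, $\Phi_{h_0}$ equals one of the $v'_k$ with $(h_0,k)\in O$. For this $k$, the form $\al_{h_0}\wedge\al_k$ vanishes identically. The claim follows by equivariance.
\end{proof}

The condition $\al_h\wedge\al_k=0$ defines a $G$-invariant equivalence relation on $\Om$. Fix $h\in\Om$, and let $I$ be its class. By Lemma \ref{walls} and Proposition \ref{wedge}, the set $I$ contains all but finitely many orbits of the stabilizer of $h$. So $I$ is infinite.

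Suppose that $k\in I$ and $du_h\wedge du_k=0$. Then the meromorphic function $\al_k/\al_h$ is real, hence constant. Comparing ranges gives $u_k=u_h$ or $u_k=1-u_h$. By $(F)$, this happens for only finitely many $k$. We can therefore fix $k\in I$ such that $du_h\wedge du_k$ is not identically zero.

Let $(a,a')$ be a regular value in the image of $(u_h,u_k):\tX_1\to\R^2$. Such values form a set of positive measure. Let $L$ be a connected component of the fibre over $(a,a')$. Its tangent spaces are the kernels of $\al_h$. Hence $L$ is a closed complex hypersurface, on which each $u_l$ with $l\in I$ has a constant value $c_l$. By $(F)$, the translates of $L$ form a locally finite family. So the image $Z$ of $L$ is an irreducible closed analytic hypersurface in $X_1$.

\begin{prop}\label{alg}
For almost every $(a,a')$ and every choice of $L$, the hypersurface $Z$ is algebraic.
\end{prop}

\begin{proof}
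Consider a puncture of $C_b$ with monodromy $\ga$. If $l\in\Om$ has a finite $\ga$-orbit, then $u_l$ is a bounded harmonic function on a finite cover of a punctured disc. So it has a limit at the puncture. Let $J_b\subset[0,1]$ be the countable set of all these limits.

Locally on $B$, these limits are given by countably many Borel functions of $b$. By Fubini's theorem, almost every $(a,a')$ satisfies $a,a'\notin J_b$ for almost all $b$. We may also assume that $a'\notin\{a,1-a\}$. Finally, excluding countably many values of $a$, we may assume that $0\notin p(Z)$.

We claim that $Z\cap C_b$ is finite when $a,a'\notin J_b$. If not, this closed analytic subset of $C_b$ accumulates at a puncture, with monodromy $\ga$ say. We obtain points $\tau_j$, with $0\leq\operatorname{Re}\tau_j\leq1$ and $\operatorname{Im}\tau_j\to\infty$, and elements $g_j\in G$ such that
\begin{equation}\label{values}
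u_{g_jl}(\tau_j)=c_l\qquad\text{for all }l\in I.
\end{equation}
Put $h_j=g_jh$ and $k_j=g_jk$. By Lemma \ref{model}, $u-m_\ga$ converges to a $\ga$-invariant vector $w_\infty\in\ell^2(\Om)$.

Outside finitely many $\ga$-orbits, each coordinate of $m_\ga$ is identically $0$ or identically $1$. Since $0<a,a'<1$ and $w_\infty$ is square summable, the $h_j$ and $k_j$ lie in finitely many $\ga$-orbits. Passing to a subsequence, assume that all the $h_j$ lie in one orbit, and likewise all the $k_j$. Both orbits are infinite, because $a,a'\notin J_b$. There are now two cases.

Suppose first that some $\ga^N$ with $N\geq1$ preserves the class $g_1I$. Then it preserves every $g_jI$. For each fixed $s$, the elements
$$h_j,\ \ga^Nh_j,\ \ldots,\ \ga^{sN}h_j$$
of $g_jI$ are distinct. Since $|du|\to0$, the corresponding coordinates of $u(\tau_j)$ all tend to $a$. By \eqref{values}, infinitely many $c_l$ lie in $[a/2,(1+a)/2]$. This contradicts $(F)$.

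Suppose next that no positive power of $\ga$ preserves $g_1I$. As $h_j$ and $k_j$ belong to the same class, we have $(h_j,k_j)=\ga^{n_j}(h_1,k_1)$ for some integers $n_j$. Thus
$$a=u_{h_1}(\tau_j-n_j),\qquad a'=u_{k_1}(\tau_j-n_j).$$
If $l$ has an infinite $\ga$-orbit, then $w_\infty(l)=0$, and the sequence $s\mapsto1_{\ga^sA}(l)$ is eventually constant in both directions. Put $\theta=(\arg\tau)/\pi$. By the definition of $m_\ga$, the difference between $u_l$ and one of the four functions $0$, $1$, $\theta$, $1-\theta$ tends to zero uniformly as $\operatorname{Im}\tau\to\infty$. Applied to $h_1$ and $k_1$, this gives $a'\in\{a,1-a\}$, again a contradiction. The claim is proved.

Now $p(Z)$ is the zero set of an entire function $F$ with $F(0)\neq0$, and it meets almost every line through $0$ in a finite set. Lemma \ref{growth} for $V=\log|F|$ shows that $\nu(r)$ is bounded. By W. Stoll's theorem \cite{St}, this implies that $p(Z)$ is algebraic. Hence so is $Z$, which is a component of $p^{-1}(p(Z))$.
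\end{proof}

\begin{lem}\label{integral}
The stabilizer $G_1$ of $I$ has finite index in $G$. On the finite \'etale cover $Y=\tX/G_1$ of $X$, there is a non-constant rational function $\varphi$ with $d\varphi\wedge\al_h=0$.
\end{lem}

\begin{proof}
A given $Z$ arises from only countably many values $(a,a')$. So Proposition \ref{alg} yields uncountably many algebraic hypersurfaces. The Chow variety of a projective closure of $X_1$ has countably many components. Stratifying it, we find a smooth connected curve $T$ and morphisms
$$T\xleftarrow{\ q\ }X'\longrightarrow X_1$$
with the following properties. The map $q$ is smooth and topologically locally trivial, with connected fibres. The second map is dominant and generically finite, and it identifies one fibre of $q$ with a dense open subset of one of our hypersurfaces $Z$.

Choose a component $\tX'$ of $X'\times_X\tX$ in which a lift of that fibre maps into $L$. The stabilizer $G'$ of $\tX'$ has finite index in $G$, since $X'\to X$ is dominant and $X$ is normal. Let $K'\subset G'$ be the image of the fundamental group of a fibre of $q$. It is normal in $G'$, and it is the stabilizer of every component of every fibre of $\tX'\to T$.

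The group $K'$ preserves $L$, so $u_{gh}=a$ on $L$ for all $g\in K'$. By $(F)$, the orbit $K'h$ is finite. Thus, on each lift of a fibre of $q$, the function $u_h$ descends to a finite cover of that fibre. A bounded pluriharmonic function on a connected smooth algebraic variety is constant. Hence $\al_h\wedge dq=0$ on $\tX'$.

The same then holds for $\al_{gh}$ with $g\in G'$, so $gh\in I$. Therefore $G'\subset G_1$, and $X'\to X$ factors through $Y$. Take a non-constant rational function on $T$, regard it as an element of $\C(X')$, and consider its minimal polynomial over $\C(Y)$. Its coefficients are constant along the leaves of $\al_h$, and at least one of them is not constant.
\end{proof}

It remains to turn $\varphi$ into a fibration of $Y$. Let $\overline S$ be the smooth projective curve whose function field is the algebraic closure of $\C(\varphi)$ in $\C(Y)$. Choose a resolution $\widehat Y\to Y$, projective over $Y$, on which we have a morphism $\hat f:\widehat Y\to\overline S$. Its general fibre is connected. As in \cite[Section 3]{ADH}, we show that $\hat f$ contracts the fibres of the resolution.

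The bounded function $u_h$ extends pluriharmonically to $\widehat Y\times_Y\tX$. It is constant on the compact connected fibres over $\tX$, so it descends to a continuous function on $\tX$. Suppose that a curve in one of these fibres dominates $\overline S$. Near a general point of the curve, $u_h$ is a function of $\hat f$, and is therefore constant. This is impossible.

By normality, $\hat f$ thus descends to a morphism $f:Y\to\overline S$. Put $S=f(Y)$. Let $S'\subset S$ be a non-empty Zariski open subset over which $\hat f$ is smooth and $f$ is a topological fibre bundle with connected fibres. As $\pi_1(f^{-1}(S'))$ maps onto $G_1$, the image $K$ of the fundamental group of a fibre is normal in $G_1$. The function $u_h$ is constant on the lifts of these fibres, and hence is $K$-invariant. By $(F)$, the orbit $Kh$ is finite. Taking for $h$ the coset $H_0$, we see that $K\cap H$ has finite index in $K$.

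Put $\Lambda=G_1/K$. Over $S'$, the covering $\tX/K\to Y$ is pulled back from a connected $\Lambda$-covering $\Sigma'\to S'$. A small loop around a point of $S\setminus S'$ has finite order in $\Lambda$, since some power of it is the image of the boundary of a holomorphic disc in $Y$. So $\Sigma'$ extends to a branched covering $\Sigma\to S$. By Riemann's extension theorem we obtain an equivariant holomorphic map $\tX/K\to\Sigma$.

This map is surjective on fundamental groups, being a bundle with connected fibres over $\Sigma'$. On the other hand, $\pi_1(\tX/K)=K$ is generated by loops in a fibre. Hence $\Sigma$ is simply connected. It carries a non-constant bounded harmonic function, induced by $u_h$, so $\Sigma\cong\D$. The group $\Lambda$ acts faithfully and properly on $\Sigma$, with quotient the algebraic curve $S$ and with finitely many branch values. It is therefore a lattice. This completes the proof of Theorem \ref{main}.

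\section{Proof of Corollaries \ref{cube} and \ref{cox}}

We use the following observation. Suppose that $A\subset G/H$ is infinite, has infinite complement, and satisfies $|A\triangle gA|<\infty$ for all $g$. Then only finitely many edges of the Schreier graph leave $A$, so $H$ has at least two ends.

For Corollary \ref{cube}, let $H$ be the stabilizer of $\mathfrak h$, and let $A$ be the set of translates of $\mathfrak h$ containing a given vertex. Only finitely many hyperplanes separate two vertices. Hence $A$ differs from each of its translates by a finite set, and for large $j$ we have $g^{-j}\mathfrak h\in A$ and $g^j\mathfrak h\notin A$. So $H$ has at least two ends. The number of halfspaces between $g^j\mathfrak h$ and $\mathfrak h$ is finite, tends to infinity with $j$, and depends only on $Hg^jH$. Thus there are infinitely many double cosets, and Theorem \ref{main} applies.

\medskip

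We turn to Corollary \ref{cox}, where (1) clearly implies (2). To see that (3) implies (1), we may assume that $W$ is irreducible. By Serre's construction, any finite group $W_0$ acts freely on a simply connected smooth projective variety $P$. If $W_0$ also acts on a connected smooth quasi-projective variety $U$, then $\pi_1((U\times P)/W_0)$ is the orbifold fundamental group of $[U/W_0]$. There are three cases.
\begin{itemize}
\item For $W$ finite, take $U$ to be a point.
\item For an affine group $W=Q^\vee\rtimes W_0$, with coroot lattice $Q^\vee$, take $U=Q^\vee\otimes\C^*$.
\item For a free product of $r$ groups of order two, take the affine curve $y^2=(x-1)\cdots(x-r)$ with its hyperelliptic involution.
\end{itemize}

Assume now that $W=\pi_1(X)$ with $X$ normal. Write $W=W_1\times W'$, where $W_1$ is irreducible and neither finite nor affine. Let $V$ be the geometric representation of $W_1$ modulo the radical of the Tits form $\beta$. Then $\beta$ is indefinite on $V$, and $\dim V\geq3$. By theorems of Y. Benoist and P. de la Harpe \cite{BH} and of E. Vinberg, $W_1$ has Zariski dense image in $O(V)$ and embeds in $PO(V)$; see \cite{Co}. In particular, its image is not relatively compact, and its subgroups of finite index act absolutely irreducibly on $V$. It follows that a finite subgroup of $W_1$ normalized by a subgroup of finite index is trivial.

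Let $H\subset W$ be the stabilizer of a root $\rho$ of $W_1$. We check the hypotheses of Theorem \ref{main}.
\begin{itemize}
\item The positive roots in the infinite orbit $W\rho$ form a set $A$ as above, so $H$ has at least two ends.
\item An invariant mean on $W\rho$ would give an invariant probability measure on $\PP(V)$. By Furstenberg's lemma \cite[Section 3.2]{Zi}, the image of $W_1$ would then be relatively compact or virtually reducible. So $H$ is stable.
\item The function $\beta(\rho,w\rho)$ is constant on double cosets. If it took finitely many values, the spanning set $W\rho$ would have finite image in $V$. So there are infinitely many double cosets.
\end{itemize}

Thus $H$ is fibred. Put $G_1=\pi_1(Y)$, and let $\tilde f:\tX\to\D$ be the lift of $f$. The normal subgroup $K\subset G_1$ has finite orbits on $G_1\rho$, which spans $V$. Its image in $W_1$ is therefore finite, hence trivial. So $W_1\cap G_1$ embeds in $\Lambda$. This group is non-amenable, so it has trivial centralizer in $PSL_2(\R)$. It follows that $K=W'\cap G_1$.

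For $w\in W$, the bounded holomorphic function $\tilde f\circ w$ is invariant under $K\cap w^{-1}Kw$, which has finite index in $K$. On a general fibre of $\tilde f$, it descends to a finite cover of a fibre of $f$, and hence is constant. Thus $\tilde f\circ w=\phi_w\circ\tilde f$ for a holomorphic map $\phi_w:\D\to\D$. The maps $\phi_w$ define an action of $W$ on $\D$ which extends that of $G_1$. Its kernel on $W_1$ is finite and normal, hence trivial.

We have embedded $W_1$ in $PSL_2(\R)$, whose finite subgroups are cyclic. Two distinct Coxeter generators never generate a cyclic group. Therefore all the labels of $W_1$ are infinite, and $W_1$ is a free product of groups of order two.

\end{document}
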